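\documentclass[12pt,oneside,reqno]{amsart}
\usepackage[a4paper,margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\hk}[1]{|\!|\!|#1|\!|\!|}

\begin{document}
\title[Configurations in dense subsets of $\Z^2$]{On distances and configurations in dense subsets of the square lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the distances, and more generally the configurations, which must occur in a set $A\subset\Z^2$ of positive upper density. We show that if $P\subset\Z^2$ is a finite set of points on a circle, then there is an integer $q$ such that $A$ contains a congruent copy of $q\sqrt nP$ for a density one sequence of sums of two squares $n$. This is a two dimensional form of Magyar's theorems on distances and simplices, which require dimension at least five. The conclusion fails for every $P$ not lying on a circle, and neither the exceptional set nor the dependence of $q$ on $A$ can be removed. The proof rests on the factorisation of lattice points into Gaussian primes.
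\end{abstract}
\maketitle

\section{Introduction}
\subsection{Large configurations in sets of positive density}
Furstenberg, Katznelson and Weiss \cite{FKW} proved that a measurable subset of $\R^2$ of positive upper density realises every sufficiently large distance, see also \cite{FM}. Bourgain \cite{B86} extended this to all large dilates of a non-degenerate simplex with $d$ vertices in $\R^d$, and observed that the statement is false for three equally spaced points on a line. Graham \cite{G94} showed that it is false for every set which does not lie on a sphere. On the other hand, Ziegler \cite{Z06} proved that all large dilates of any finite set occur up to an arbitrarily small error.

The problem for the integer lattice was taken up by Magyar \cite{M08}. He showed that if $d\geq5$ and $A\subset\Z^d$ has positive upper density, then $q\sqrt n$ is a distance between points of $A$ for all large $n$, where the integer $q$ depends only on the density. Some such factor is needed, since $A$ may be a sublattice. Subsequently, Magyar \cite{M09} treated non-degenerate simplices with $k+1$ vertices when $d>2k+4$. There are now versions for trees \cite{Bu18,LM20} and for products of simplices \cite{LM22}, and we refer to \cite{GP26,PW26} for recent developments, including the quantitative work of Lott, Magyar and Ponagandla. General spherical configurations were handled by Lyall, Magyar and Parshall \cite{LMP20} in high dimensional spaces over finite fields.

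The theorems of Magyar and their extensions depend on asymptotic formulas for exponential sums over the integer solutions of quadratic equations in many variables. No such formula holds in the plane, where a circle of radius $\sqrt n$ carries only $n^{o(1)}$ lattice points. To the best of our knowledge, the problem in $\Z^2$ has remained open even for distances. Our aim is to solve it for all finite configurations.

\subsection{Configurations in $\Z^2$}
We identify $\Z^2$ with the ring $\OO=\Z[i]$. The squared distances between lattice points form the set $S=\{n\geq1:n=a^2+b^2,\ a,b\in\Z\}$. We write $S(X)=S\cap[1,X]$, and say that $S'\subset S$ has \emph{density one} if $|S'\cap[1,X]|/|S(X)|\to1$. For $n\in S$, let
$$\mathcal E_n=\{\xi\in\OO:|\xi|^2=n\},\qquad N_n=|\mathcal E_n|.$$
If $P\subset\OO$ and $\xi\in\mathcal E_n$, then $x+\xi P$ is congruent to $\sqrt nP$. A set $A\subset\OO$ has \emph{positive upper Banach density} if it occupies a fixed positive proportion of some arbitrarily large squares. Our main result is the following.

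\begin{thm}\label{thm:main}
Let $P\subset\Z^2$ be a finite set lying on a circle, and let $A\subset\Z^2$ have positive upper Banach density. Then there are an integer $q\geq1$ and a density one set $S'\subset S$ such that, for every $n\in S'$,
$$x+q\xi P\subset A\qquad\text{for some }x\in\OO\text{ and }\xi\in\mathcal E_n.$$
In particular, $A$ contains a congruent copy of $q\sqrt nP$ for every $n\in S'$.
\end{thm}

Taking $P=\{0,1\}$, we see that $q\sqrt n$ is a distance in $A$ for almost all $n\in S$. The theorem also covers every non-degenerate lattice triangle, every lattice rectangle and every cyclic lattice polygon. Our proof gives no rate of decay for the exceptional set. However, none of the three restrictions in the statement can be dropped.

\begin{prop}\label{prop:sharp}
\begin{enumerate}
\item If a finite set $P\subset\Z^2$ lies on no circle, there is a set $A$ of positive density such that, for every $q\geq1$, the $n$ for which $A$ contains a congruent copy of $q\sqrt nP$ have upper density at most $1/2$ in $S$.
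\item For every $q\geq1$ there is a set $A$ of density $1/2$ which realises none of the distances $q\sqrt n$ with $n$ odd.
\item There is a set $A$ of positive density such that, for every $q\geq1$, the distance $q\sqrt n$ is missing from $A$ along a sequence of odd square-free $n\in S$ with $N_n\to\infty$.
\end{enumerate}
\end{prop}

Theorem \ref{thm:main} comes from a general statement about averages over the lattice points of a typical circle, to which we now turn.

\subsection{Correlations and lattice points on circles}
For $a:\OO\to\C$ and $n\in S$, put
$$\langle a\rangle_n=\frac1{N_n}\sum_{\xi\in\mathcal E_n}a(\xi).$$
Our starting point is the method of Klurman and Sartori \cite{KS21}, which builds on Bombieri and Bourgain \cite{BB} and on \cite{BMW,CKW20}. To show that sums of points of a typical $\mathcal E_n$ have no unexpected cancellation in a given direction, they factor the points into Gaussian primes and freeze the smaller primes. A cancellation then pins down the argument of the next prime, and so it is rare. We likewise write $\xi=\eta\zeta$, where $\eta$ collects the small primes, freeze $\eta$ and let $\zeta$ vary. In our problem, a correlation between $a(\eta\zeta)$ and $a(\eta'\zeta)$ will pin down the argument of $\eta/\eta'$.

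Let $\mathcal C_k$ be the closed convex hull, for pointwise convergence, of the sequences
\begin{equation}\label{eq:Ck}
\zeta\mapsto\int\prod_{j=1}^kf_j(T_j^\zeta\omega)\,d\mu(\omega),\qquad\zeta\in\OO,
\end{equation}
where $T_1,\dots,T_k$ are commuting measure preserving actions of $(\OO,+)$ on a probability space and $|f_j|\leq1$.

\begin{thm}\label{thm:circles}
Let $k\geq1$, $0<\eps<1$ and $a\in\mathcal C_k$. Suppose that there is a finite set $\Theta\subset\C$ such that
\begin{equation}\label{eq:mixing}
\limsup_{R\to\infty}\Big|\E_{v\in B_R}\,a\big(\eta(b+Wv)\big)\,\overline{a\big(\eta'(b+Wv)\big)}\Big|\leq\eps
\end{equation}
for all $b\in\OO$, all integers $W\geq1$, and all non-zero $\eta,\eta'\in\OO$ with $|\eta|=|\eta'|$ and $\eta/\eta'\notin\Theta$. Here $\E_{v\in B_R}$ is the average over $B_R=\Z^2\cap[-R,R]^2$. Then
$$\limsup_{X\to\infty}\frac1{|S(X)|}\sum_{n\in S(X)}|\langle a\rangle_n|^2\ll_k\sqrt\eps.$$
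\end{thm}

The hypothesis resembles the criterion of Daboussi and K\'atai \cite{K86} for orthogonality to multiplicative functions, which was applied to nilsequences by Frantzikinakis and Host \cite{FH17} and, over $\Z[i]$, by Sun \cite{S18}. One difference is that we may only compare dilations of equal norm. Another is that the points on typical circles form a subset of $\Z^2$ of density zero, so that a sieve is needed.

By a \emph{system} $(\Omega,\mu,T)$ we mean a measure preserving action of $(\OO,+)$ on a standard probability space. We shall deduce that, on almost every circle, the number of configurations is governed by congruences alone.

\begin{thm}\label{thm:formula}
Let $z_1,\dots,z_k\in\OO$, with $k\geq2$, be distinct points on a circle. Let $(\Omega,\mu,T)$ be an ergodic system, let $E\subset\Omega$ be measurable, and put
\begin{equation}\label{eq:c}
c(\xi)=\mu\big(T^{-z_1\xi}E\cap\dots\cap T^{-z_k\xi}E\big).
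\end{equation}
Then the limit
$$c^\flat(\xi)=\lim_{j\to\infty}\ \lim_{R\to\infty}\E_{v\in B_R}\,c(\xi+j!\,v)$$
exists, and $\langle c\rangle_n-\langle c^\flat\rangle_n\to0$ as $n\to\infty$ along a density one subset of $S$.
\end{thm}

\subsection{Notation}
The symbols $\ll$ and $O(\cdot)$ have their usual meaning, with subscripts indicating dependence on parameters. The letter $p$ denotes a rational prime, called \emph{split} if $p\equiv1\pmod4$. We write $e(t)=e^{2\pi it}$, and $\|t\|$ for the distance from $t\in\R$ to $\Z$. The average over a finite set $B$ is $\E_{v\in B}$, while $\E_v$ stands for $\lim_{R\to\infty}\E_{v\in B_R}$. A bounded sequence $a$ is \emph{null} if $\E_v|a(v)|=0$. In that case so is $v\mapsto a(b+\eta v)$, for all $b\in\OO$ and $\eta\in\OO\setminus\{0\}$.

\section{Proof of the results on lattice points}
\subsection{Number theoretic preliminaries}
Recall that $N_n/4$ is multiplicative and equals $2$ at split primes. If $m,n\in S$ are coprime, multiplication maps $\mathcal E_m\times\mathcal E_n$ onto $\mathcal E_{mn}$ and is four to one. Hence
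\begin{equation}\label{eq:factor}
\langle a\rangle_{mn}=\E_{\zeta\in\mathcal E_n}\E_{\eta\in\mathcal E_m}a(\eta\zeta).
\end{equation}
The theorems of Landau and Mertens, see \cite{FI}, give, with a constant $C>0$,
\begin{equation}\label{eq:landau}
|S(X)|\sim\frac{CX}{\sqrt{\log X}},\qquad\prod_{p\leq y,\ p\text{ split}}\Big(1-\frac1p\Big)\asymp\frac1{\sqrt{\log y}}.
\end{equation}
We also use the fundamental lemma of the sieve \cite[Section 6.5]{FI}, in the following form.

\begin{lem}\label{lem:fundamental}
Let $K\geq1$, and let $s$ be large in terms of $K$. Let $\mathcal P$ be a set of primes not exceeding $D$. For $p\in\mathcal P$, let $E_p$ be an event and let $0\leq\beta_p\leq\min(1/2,K/p)$. For square-free $d$ composed of primes of $\mathcal P$, put $r_d=\mathbb P(\bigcap_{p|d}E_p)-\prod_{p|d}\beta_p$. Then the probability that no $E_p$ occurs is
$$\big(1+O_K(e^{-s})\big)\prod_{p\in\mathcal P}(1-\beta_p)+O\Big(\sum_{d\leq D^s}|r_d|\Big).$$
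\end{lem}

Finally, the elements of $\mathcal C_k$ are bounded by $1$. The class is stable under change of sign, complex conjugation, and the substitutions $\zeta\mapsto b+\eta\zeta$ with $b,\eta\in\OO$. It is also stable under products, as one sees by using the actions $T_j\times T_j'$ and the functions $f_j\otimes f_j'$ in \eqref{eq:Ck}.

\subsection{Circles without small prime factors}
Throughout the rest of this section, the integers $y$ and $s$ are large in terms of $k$, and
$$\Delta=(e^{-s}+y^{-1})^{1/2^k}.$$
We first show that sequences in $\mathcal C_k$ have almost the same average on a sifted set as on the whole lattice. The use of uniformity norms for such a comparison follows Frantzikinakis, Host and Kra \cite{FHK07}. Sieve majorants for sums of two squares appear in the work of Matthiesen \cite{Ma12}.

\begin{lem}\label{lem:uniform}
Let $\mathcal P$ be the set of split primes in $(y,R^{1/(8s)}]$. For each $p\in\mathcal P$, choose a Gaussian prime $\pi_p$ of norm $p$ and an element $b_p\in\OO$. Put
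$$V=\prod_{p\in\mathcal P}\Big(1-\frac1p\Big),\qquad\nu(v)=V^{-1}\mathbf 1\big[\pi_p\nmid v-b_p\text{ for all }p\in\mathcal P\big].$$
Then, uniformly in these choices and in $a\in\mathcal C_k$,
$$\big|\E_{v\in B_R}(\nu(v)-1)a(v)\big|\ll_k\Delta+o_{R\to\infty}(1).$$
\end{lem}

\begin{proof}
We may assume that $a$ is of the form \eqref{eq:Ck}. Put $g=\nu-1$, so that $|g|\leq V^{-1}\ll\log R$. Replacing $v$ by $v+h_1+\dots+h_k$ and averaging over $h_1,\dots,h_k\in B_{\sqrt R}$ therefore changes the average by $o(1)$. The change of variable $\omega\mapsto T_1^{-h_1}\cdots T_k^{-h_k}\omega$ gives
$$a(v+h_1+\dots+h_k)=\int\prod_{j=1}^kf_j\Big(T_j^v\prod_{l\neq j}T_j^{h_l}T_l^{-h_l}\omega\Big)d\mu(\omega),$$
and the $j$-th factor does not depend on $h_j$. For fixed $v$ and $\omega$, we apply the Cauchy--Schwarz inequality once for each $j$, removing the $j$-th factor and doubling the variable $h_j$. By H\"older's inequality in $v$ and $\omega$, the $2^k$-th power of the modulus of the shifted average is then at most
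\begin{equation}\label{eq:box}
\E_{v\in B_R}\,\E_{h_1^0,h_1^1,\dots,h_k^0,h_k^1\in B_{\sqrt R}}\prod_{\sigma\in\{0,1\}^k}g(L_\sigma),\qquad L_\sigma=v+h_1^{\sigma_1}+\dots+h_k^{\sigma_k}.
\end{equation}

Fix $\Sigma\subset\{0,1\}^k$, and let $E_p$ be the event that $\pi_p\mid L_\sigma-b_p$ for some $\sigma\in\Sigma$. Let $\beta_p$ be its probability when all the variables are uniform modulo $p$. Any two of the forms $L_\sigma$ are linearly independent over $\OO/\pi_p\OO=\mathbb F_p$, so
$$\beta_p=|\Sigma|/p+O_k(p^{-2}),\qquad\prod_{p\in\mathcal P}(1-\beta_p)=V^{|\Sigma|}\big(1+O_k(y^{-1})\big).$$
The joint law of the variables in \eqref{eq:box} modulo $d$ is within $O_k(d/\sqrt R)$ of the uniform law in total variation. By the Chinese remainder theorem, $r_d\ll_kd/\sqrt R$. Lemma \ref{lem:fundamental}, with $K=2^k$ and $D^s=R^{1/8}$, shows that the average of $\prod_{\sigma\in\Sigma}\nu(L_\sigma)$ is
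$$1+O_k(e^{-s}+y^{-1})+O_k\big(V^{-2^k}R^{-1/4}\big).$$
When we expand the product in \eqref{eq:box} the main terms cancel, and the lemma follows.
\end{proof}

Let $S_y(Y)$ be the set of square-free $n\in S(Y)$ with no prime factor $p\leq y$, and let $W=\prod_{p\leq y}p$.

\begin{lem}\label{lem:rough}
Let $u\in\mathcal C_k$ be non-negative, and suppose that $\limsup_R\E_{v\in B_R}u(b+Wv)\leq\theta$ for every $b\in\OO$. Then
$$\limsup_{Y\to\infty}\frac{\sqrt{\log Y}}Y\sum_{n\in S_y(Y)}\langle u\rangle_n\ll_k\sqrt{\frac s{\log y}}\,(\theta+\Delta).$$
\end{lem}

\begin{proof}
For each split $p$, let $\pi_p$ be one of the two non-associate Gaussian primes above $p$, chosen uniformly and independently. Every $n\in S_y(Y)$ is a product of distinct split primes. So, for $\zeta\in\mathcal E_n$, the probability that no $\pi_p$ divides $\zeta$ is $4/N_n$. Consequently, $4\sum_{n\in S_y(Y)}\langle u\rangle_n$ is the expectation of
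\begin{equation}\label{eq:random}
\sum_{\zeta:\ |\zeta|^2\in S_y(Y)}u(\zeta)\,\mathbf 1[\pi_p\nmid\zeta\text{ for all split }p],
\end{equation}
and it suffices to bound \eqref{eq:random} uniformly in the choice of the $\pi_p$.

Let $Y$ be large and $R=2\sqrt Y/W$. Each $\zeta$ in the sum has the form $b+Wv$, where $v\in B_R$ and $b$ belongs to a fixed set of representatives of $(\OO/W\OO)^\times$. By \eqref{eq:landau}, there are $O(W^2/\log y)$ values of $b$. As $u\geq0$, we may keep only the conditions $\pi_p\nmid b+Wv$ with $p\in\mathcal P$, each of which excludes one class of $v$ modulo $\pi_p$. Lemma \ref{lem:uniform}, applied to $v\mapsto u(b+Wv)$, bounds \eqref{eq:random} by
$$\ll_k\frac{W^2}{\log y}\,|B_R|\,V\,(\theta+\Delta+o(1)).$$
Since $W^2|B_R|\ll Y$ and $V\ll\sqrt{s\log y/\log Y}$ for large $Y$, this is the required estimate.
\end{proof}

\subsection{Proof of Theorem \ref{thm:circles}}
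\begin{proof}[Proof of Theorem \ref{thm:circles}]
We discard those $n\in S(X)$ which are divisible by $p^2$ for some $p>y$, or by $p^{2y}$ for some $p\leq y$. If $t^2\mid n$ then $n/t^2\in S$. So, by \eqref{eq:landau}, the number of discarded $n$ is at most
$$\sum_{y<p\leq X^{1/4}}|S(X/p^2)|+O(X^{3/4})+y|S(X/4^y)|\ll\big(y^{-1}+o(1)\big)|S(X)|.$$
Each remaining $n$ equals $mn'$, where $n'\in S_y(X/m)$ and $m$ lies in a finite set $\mathcal M\subset S$, independent of $X$, whose elements have no prime factor larger than $y$. By \eqref{eq:factor} and the Cauchy--Schwarz inequality,
$$|\langle a\rangle_{mn'}|^2\leq\langle u_m\rangle_{n'},\qquad u_m(\zeta)=\big|\E_{\eta\in\mathcal E_m}a(\eta\zeta)\big|^2=\E_{\eta,\eta'\in\mathcal E_m}a(\eta\zeta)\overline{a(\eta'\zeta)}.$$
The sequence $u_m$ is non-negative and belongs to $\mathcal C_k$. The proportion of pairs with $\eta/\eta'\in\Theta$ is at most $|\Theta|/N_m$. Thus, by \eqref{eq:mixing}, Lemma \ref{lem:rough} applies to $u_m$ with $\theta=\eps+|\Theta|/N_m$. Summing over $m$, we obtain
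$$\limsup_{X\to\infty}\E_{n\in S(X)}|\langle a\rangle_n|^2\ll_k\frac1y+\sqrt{\frac s{\log y}}\sum_{m\in\mathcal M}\frac1m\Big(\eps+\Delta+\frac{|\Theta|}{N_m}\Big).$$
Comparing with Euler products and using \eqref{eq:landau}, we have
$$\sum_{m\in\mathcal M}\frac1m\ll(\log y)^{1/2},\qquad\sum_{m\in\mathcal M}\frac1{mN_m}\ll\prod_{p\leq y,\ p\text{ split}}\Big(1+\frac1{2p}\Big)\ll(\log y)^{1/4}.$$
Letting $y\to\infty$ leaves the bound $O_k\big(\sqrt s\,(\eps+e^{-s/2^k})\big)$. We conclude by taking $s=s_0+\lceil2^k\log(1/\eps)\rceil$, with $s_0$ large in terms of $k$.
\end{proof}

\section{Formula for the number of configurations on a circle}
In this section $z_1,\dots,z_k$, the system and the sequence $c$ are as in Theorem \ref{thm:formula}. Our goal is to verify \eqref{eq:mixing} for $c-c^\flat$.

\subsection{Equidistribution premises}
Let $G$ be a connected and simply connected nilpotent Lie group, with Lie algebra $\mathfrak g$, and let $\Gamma$ be a lattice in $G$. The $\Q$-span $\mathfrak g_\Q$ of $\log\Gamma$ is a rational form of $\mathfrak g$, and the word \emph{rational} will refer to it. We use the following standard facts \cite[Chapter 5]{CG}. The terms $\mathfrak g=\mathfrak g^{(1)}\supset\mathfrak g^{(2)}\supset\cdots$ of the lower central series are rational. If $\mathfrak h$ is a rational subalgebra, then $\Gamma\cap\exp\mathfrak h$ is a lattice in $\exp\mathfrak h$. Conjugation by an element of $\exp\mathfrak g_\Q$ takes $\Gamma$ to a commensurable lattice.

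A map $g:\R^t\to G$ is \emph{polynomial} of degree at most $d$ if $\log g$ is. By the Baker--Campbell--Hausdorff formula, products of polynomial maps are polynomial. A \emph{horizontal character} is a linear map $\chi:\mathfrak g\to\R$ which vanishes on $[\mathfrak g,\mathfrak g]$ and is integer valued on $\log\Gamma$.

\begin{lem}[Leibman, Green--Tao]\label{lem:equi}
Let $F$ be continuous on $G/\Gamma$, and let $d,t\geq1$.
\begin{enumerate}
\item For every polynomial map $g:\R^t\to G$, the averages of $F(g(v)\Gamma)$ converge along all F{\o}lner sequences in $\Z^t$, to a common limit $\mathcal A(F,g)$.
\item For every $\eps>0$ there is a finite set $\Xi$ of non-zero horizontal characters with the following property. If $g$ has degree at most $d$ and $|\mathcal A(F,g)-\int F|>\eps$, then for some $\chi\in\Xi$ all the non-constant coefficients of the polynomial $\chi(\log g)$ are rational.
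\end{enumerate}
\end{lem}

\begin{proof}
Part (1) is \cite[Theorem A]{L05b}. For (2) we may assume that $F$ is Lipschitz. All maps of degree at most $d$ are adapted to the single rational filtration $G_j=\exp\mathfrak g^{(\lceil j/d\rceil)}$, $j\geq1$. Apply \cite[Theorem 8.6]{GT12} to the cube $[1,N]^t$, with $N$ large (see the erratum for this case of equal sides). It gives a non-zero $\chi$, from a finite set independent of $g$ and $N$, such that the non-constant coefficients of $\chi(\log g)$ in the binomial basis are within $O(1/N)$ of integers. Some $\chi$ occurs for infinitely many $N$, and for it these coefficients are integers.
\end{proof}

By part (1), $\mathcal A(F,g)$ can also be computed by taking the limits in one group of variables after another, since such an iterated limit is a limit along a suitable F{\o}lner sequence of boxes.

Fix a $\Q$-linear subspace $\mathbb I\subset\R$ such that $\R=\Q\oplus\mathbb I$. We call a polynomial map $g$ \emph{pure} if the coordinates of $\log g$, in a rational basis, have all their coefficients in $\mathbb I$. We call it \emph{rational} if they have all their coefficients in $\Q$. Purity is preserved by affine substitutions with rational coefficients. The next lemma is a qualitative relative of the factorisation theorem of \cite{GT12}.

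\begin{lem}\label{lem:pure}
Let $g:\C\to G$ be polynomial with $g(0)=1$, and let $F:G/\Gamma\to[0,1]$ be continuous. There are a pure map $g_0$ with $g_0(0)=1$, a subgroup $\Gamma_0\subset\Gamma$ of finite index, an integer $M\geq1$, and continuous functions $F_r:G/\Gamma_0\to[0,1]$ depending only on $r\in\OO$ modulo $M$, such that
$$F(g(x)\Gamma)=F_x(g_0(x)\Gamma_0)\qquad\text{for all }x\in\OO.$$
\end{lem}

\begin{proof}
A $\mathfrak g$-valued polynomial is uniquely the sum of a part with rational coefficients and a part with coefficients in $\mathbb I$. If it takes values in a rational subspace, then so do both parts. Suppose that the rational part $\rho$ of $\log g$ takes values in $\mathfrak g^{(j)}$. Then
$$\log\big(g\exp(-\rho)\big)\equiv\log g-\rho\pmod{\mathfrak g^{(j+1)}},$$
so the rational part of the left hand side takes values in $\mathfrak g^{(j+1)}$. Starting from $j=1$ and iterating, we obtain $g=g_0\gamma$, with $g_0$ pure, $\gamma$ rational and $g_0(0)=\gamma(0)=1$.

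Take Mal'cev coordinates in which $\Gamma$ is the set of integer points. The coordinates of $\gamma(x)^{-1}\gamma(x+v)$ are rational polynomials in the coordinates of $x$ and $v$, and they vanish at $v=0$. So, for a suitable $M$, they are integers whenever $x\in\OO$ and $v\in M\OO$. Thus $\gamma(x)\Gamma$ depends only on $x$ modulo $M$. We take $\Gamma_0=\bigcap_r\gamma(r)\Gamma\gamma(r)^{-1}$ and $F_r(u\Gamma_0)=F(u\gamma(r)\Gamma)$.
\end{proof}

\subsection{Reduction to nilsequences}
For a bounded real function $f$ on a system, write $\partial_hf=f\cdot(f\circ T^h)$. The Host--Kra seminorms are defined by
$$\hk f_1^2=\E_h\int\partial_hf\,d\mu,\qquad\hk f_{l+1}^{2^{l+1}}=\E_h\hk{\partial_hf}_l^{2^l}.$$
A \emph{nilsystem} is an action by translations on a compact quotient of a nilpotent Lie group by a discrete subgroup, with the Haar measure. The following structure theorem is due to Host and Kra \cite{HK05} for actions of $\Z$, and to Griesmer \cite{Gr09} for actions of $\Z^d$; see also \cite{CS23}.

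\begin{lem}\label{lem:structure}
Every ergodic system has a factor $\mathcal Z$, which is an inverse limit of ergodic nilsystems, such that $\hk{f-f_{\mathcal Z}}_{k+1}=0$ for all bounded real $f$. Here $f_{\mathcal Z}$ is the conditional expectation of $f$ on $\mathcal Z$.
\end{lem}

The next lemma is the analogue for $\OO$ of an estimate of Bergelson, Host and Kra \cite{BHK05}. Its proof is postponed to Appendix \ref{appendix}.

\begin{lem}\label{lem:null}
Let $f_1,\dots,f_k$ be real functions bounded by $1$, with $\hk{f_j}_{k+1}=0$ for some $j$. Then the sequence $\xi\mapsto\int\prod_jf_j\circ T^{z_j\xi}\,d\mu$ is null.
\end{lem}

By a \emph{nilsequence} we shall mean a sequence $\psi(x)=F(g(x)\Gamma)$, with $F$ and $g$ as in Lemma \ref{lem:pure}. For such $\psi$, let
$$c_\psi(\xi)=\E_x\prod_{j=1}^k\psi(x+z_j\xi).$$

\begin{lem}\label{lem:reduction}
There is a null sequence $c_0$ such that, for every $\eps>0$, some nilsequence $\psi$ satisfies $|c-c_0-c_\psi|\leq\eps$ on $\OO$.
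\end{lem}

\begin{proof}
Let $f=\mathbf 1_E$ and $c_{\mathcal Z}(\xi)=\int\prod_jf_{\mathcal Z}\circ T^{z_j\xi}\,d\mu$. By telescoping and Lemmas \ref{lem:structure} and \ref{lem:null}, the sequence $c_0=c-c_{\mathcal Z}$ is null. Choose an ergodic nilsystem which is a factor of $\mathcal Z$, and a continuous function $F$ on it with values in $[0,1]$, such that $\|f_{\mathcal Z}-F\|_{L^1}\leq\eps/k$. Replacing $f_{\mathcal Z}$ by $F$ changes $c_{\mathcal Z}$ by at most $\eps$ at every point. Ergodic nilsystems are uniquely ergodic \cite{L05a}, so the resulting sequence is $c_\psi$, where $\psi(x)=F(T^x\omega_0)$ for any point $\omega_0$.

By \cite[Section 1.11]{L05a}, the nilmanifold embeds in some $G/\Gamma$, with $G$ connected and simply connected, in such a way that $T^1$ and $T^i$ are restrictions of translations by elements $\tau_1,\tau_2\in G$. Extend $F$ continuously, with values in $[0,1]$, and write $\omega_0=u\Gamma$. Then $\psi(x)=F(ug(x)\Gamma)$, where $g(x_1+ix_2)=u^{-1}\tau_1^{x_1}\tau_2^{x_2}u$. Hence $\psi$ is a nilsequence.
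\end{proof}

\subsection{The exceptional rotations}
The following proposition is the only place where we use that the $z_j$ lie on a circle. This assumption enters through the ultrahyperbolic equation, familiar from \'Asgeirsson's mean value theorem \cite{A37}.

\begin{prop}\label{prop:rotations}
Let $\psi$ be a nilsequence. There are an integer $M\geq1$ and an $M\OO$-periodic function $c_{\rm per}:\OO\to[0,1]$ such that $a=c_\psi-c_{\rm per}$ has the following properties.
\begin{enumerate}
\item $\E_v\,a(b+Wv)=0$ for all $b\in\OO$ and all integers $W\geq1$.
\item For every $\eps>0$ there is a finite set $\Theta$ such that \eqref{eq:mixing} holds for all $b$, $W$ and all non-zero $\eta,\eta'\in\OO$ with $\eta/\eta'\notin\Theta$.
\end{enumerate}
\end{prop}

\begin{proof}
Write $\psi(x)=F_x(g_0(x)\Gamma_0)$ as in Lemma \ref{lem:pure}, and let $d$ be the degree of $g_0$. Consider the pure map
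$$h:\C^2\to G^k,\qquad h(x,\xi)=\big(g_0(x+z_1\xi),\dots,g_0(x+z_k\xi)\big).$$
Let $\mathfrak h$ be the smallest rational subalgebra of $\mathfrak g^k$ containing all the values of $\log h$. Put $H=\exp\mathfrak h$ and $\Lambda=H\cap\Gamma_0^k$. For $x,\xi\in\OO$, let $I_{x,\xi}$ be the integral of $F_{x+z_1\xi}\otimes\dots\otimes F_{x+z_k\xi}$ over $H/\Lambda$, and let $\Phi_{x,\xi}$ be the restriction of this function to $H/\Lambda$, minus $I_{x,\xi}$. Both depend only on $x$ and $\xi$ modulo $M$, and $\int\Phi_{x,\xi}=0$. Setting $c_{\rm per}(\xi)=\E_xI_{x,\xi}$, we have
\begin{equation}\label{eq:a}
a(\xi)=\E_x\,\Phi_{x,\xi}\big(h(x,\xi)\Lambda\big).
\end{equation}

For a horizontal character $\chi$ of $H/\Lambda$, consider the real polynomial
$$\phi_\chi(x,\xi)=\chi(\log h(x,\xi)).$$
We claim that it has three properties:
\begin{enumerate}
\item[(a)] its coefficients lie in $\mathbb I$, and $\phi_\chi(0,0)=0$;
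\item[(b)] if $\chi\neq0$, then $\phi_\chi\neq0$;
\item[(c)] if it does not depend on $x$, then it is a harmonic function of $\xi$.
\end{enumerate}
Extending $\chi$ to a rational linear functional on $\mathfrak g^k$, we can write
$$\phi_\chi(x,\xi)=\sum_{j=1}^kQ_j(x+z_j\xi),$$
where each $Q_j$ is a rational linear combination of the coordinates of $\log g_0$. This gives (a). If $\chi\neq0$ and $\phi_\chi=0$, then $\ker\chi$ is a proper rational subalgebra of $\mathfrak h$ containing the values of $\log h$. This contradicts the choice of $\mathfrak h$ and gives (b). For (c), let $z_0\in\C$ and $\varrho>0$ be such that $|z_j-z_0|=\varrho$ for all $j$. In the variables $w=x+z_0\xi$ and $\xi$, the $j$-th summand is $Q_j(w+(z_j-z_0)\xi)$. Since multiplication by $z_j-z_0$ is a similarity of ratio $\varrho$, each summand, and therefore their sum, satisfies
$$\nabla_\xi^2\phi=\varrho^2\,\nabla_w^2\phi.$$
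If $\phi_\chi$ is a function of $\xi$ alone, the right hand side vanishes. This proves (c).

To prove (1), put $\xi=b+Wv$ in \eqref{eq:a} and split $x$ and $v$ into classes modulo $M$. On each class we average a fixed function of integral zero along $h$ composed with an invertible rational affine substitution. For $\chi\neq0$, by (a) and (b), the same substitution turns $\phi_\chi$ into a non-constant polynomial with coefficients in $\mathbb I$. It thus has an irrational non-constant coefficient. By Lemma \ref{lem:equi}, applied with every $\eps>0$, the average is zero.

To prove (2), write $\zeta=b+Wv$. The sequence $a$ is real, and by \eqref{eq:a} the mean in \eqref{eq:mixing} equals
$$\E_v\E_x\E_{x'}\ \Phi_{x,\eta\zeta}\big(h(x,\eta\zeta)\Lambda\big)\,\Phi_{x',\eta'\zeta}\big(h(x',\eta'\zeta)\Lambda\big).$$
Split $x,x',v$ into classes modulo $M$. On each class we average one of the finitely many functions $\Phi_{r,t}\otimes\Phi_{r',t'}$, all of integral zero, along a polynomial map $\R^6\to H\times H$ of degree at most $d$. Lemma \ref{lem:equi}, applied to these functions, gives a finite set $\Xi$ of pairs $(\chi,\chi')\neq(0,0)$. Importantly, $\Xi$ does not depend on $\eta,\eta',b$ or $W$.

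Suppose that \eqref{eq:mixing} fails. Then, for some $(\chi,\chi')\in\Xi$, the polynomial
$$\phi_\chi(x,\eta\zeta)+\phi_{\chi'}(x',\eta'\zeta)$$
has rational non-constant coefficients after an invertible rational affine substitution in $(x,x',\zeta)$. By (a) these coefficients also lie in $\mathbb I$, so they vanish. The polynomial is therefore constant, and it is zero at the origin. Hence
\begin{equation}\label{eq:relation}
\phi_\chi(x,\eta\zeta)=-\phi_{\chi'}(x',\eta'\zeta)\qquad\text{for all }x,x',\zeta\in\C.
\end{equation}
In particular, $\phi_\chi$ and $\phi_{\chi'}$ do not depend on their first variable. By (b) one of them is non-zero, and so both are. By (a) and (c), there are unique complex numbers $\alpha_l,\alpha_l'$ such that
$$\phi_\chi=\operatorname{Re}\sum_{l=1}^d\alpha_l\xi^l,\qquad\phi_{\chi'}=\operatorname{Re}\sum_{l=1}^d\alpha_l'\xi^l.$$
Let $l$ be the least index with $\alpha_l\neq0$. Then \eqref{eq:relation} gives $(\eta/\eta')^l=-\alpha_l'/\alpha_l$. Thus each pair in $\Xi$ allows at most $d$ values of $\eta/\eta'$, and we take $\Theta$ to be the set of all these values.
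\end{proof}

\subsection{Proof of Theorem \ref{thm:formula}}
\begin{proof}[Proof of Theorem \ref{thm:formula}]
Given a small $\eps>0$, choose $\psi$ by Lemma \ref{lem:reduction}, and then $M$, $c_{\rm per}$ and $a$ by Proposition \ref{prop:rotations}. The means $\E_v\,c(\xi+Wv)$ exist, because $c-c_0$ is a uniform limit of sequences for which they do. Whenever $M\mid W$, part (1) of the proposition gives
$$|\E_v\,c(\xi+Wv)-c_{\rm per}(\xi)|\leq\eps.$$
As $\eps$ is arbitrary, the limit $c^\flat$ exists, and $|c^\flat-c_{\rm per}|\leq\eps$. We record for later use that, for all $\xi\in\OO$ and all positive multiples $W$ of $M$,
\begin{equation}\label{eq:continuity}
|\E_v\,c(\xi+Wv)-c^\flat(\xi)|\leq2\eps,\qquad|c^\flat(W\xi)-c^\flat(0)|\leq2\eps.
\end{equation}

Taking $T_j^\zeta=T^{z_j\zeta}$ in \eqref{eq:Ck}, we see that $c\in\mathcal C_k$. The sequence $c^\flat$ is obtained from translates of $c$ by averaging and taking limits, so $(c-c^\flat)/2\in\mathcal C_k$. Moreover, $|c-c^\flat-a-c_0|\leq2\eps$. Null sequences do not affect the left hand side of \eqref{eq:mixing}. Hence, by part (2) of the proposition, $(c-c^\flat)/2$ satisfies the hypothesis of Theorem \ref{thm:circles} with $O(\eps)$ in place of $\eps$. Letting $\eps\to0$, we find that
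$$\lim_{X\to\infty}\E_{n\in S(X)}\big|\langle c\rangle_n-\langle c^\flat\rangle_n\big|^2=0.$$
Chebyshev's inequality and a diagonal argument now give convergence along a set of density one.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}
\subsection{Positivity of the main term}
We use the multidimensional Szemer\'edi theorem of Furstenberg and Katznelson \cite{FK78}. It states that, given a finite $P\subset\Z^2$ and $\delta>0$, there is an integer $L$ such that every subset of $B_L$ with at least $\delta|B_L|/2$ elements contains $x+tP$ for some $x\in\Z^2$ and some integer $t\geq1$. The usual averaging argument gives the following.

\begin{lem}\label{lem:positive}
In the setting of Theorem \ref{thm:formula}, if $\mu(E)>0$ then $c^\flat(0)>0$.
\end{lem}

\begin{proof}
Put $\delta=\mu(E)$. Translating $P=\{z_1,\dots,z_k\}$ does not change $c$, so we may assume that $z_1=0$. Then $x+tP\subset B_L$ forces $x\in B_L$ and $t\leq2L$. Fix $\zeta\in\OO$. The set $\{x\in B_L:T^{x\zeta}\omega\in E\}$ has average size $\delta|B_L|$, so it has at least $\delta|B_L|/2$ elements for a set of $\omega$ of measure at least $\delta/2$. For these $\omega$ it contains some $x+tP$. For given $x$ and $t$, this event has measure $c(t\zeta)$. Therefore
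$$\frac\delta2\leq|B_L|\sum_{t=1}^{2L}c(t\zeta).$$
Averaging over $\zeta\in j!\,\OO$ and letting $j\to\infty$, we deduce from \eqref{eq:continuity} that $c^\flat(0)\geq\delta/(4L|B_L|)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
\begin{proof}[Proof of Theorem \ref{thm:main}]
We may assume that $|P|\geq2$, and we apply Furstenberg's correspondence principle. Let $\Omega\subset\{0,1\}^\OO$ be the closure of the orbit of $\mathbf 1_A$ under the shifts $T^x$, and let $E=\{\omega\in\Omega:\omega(0)=1\}$. Averaging the orbit over large squares in which $A$ is dense, and passing to a weak limit, we get an invariant probability measure giving positive mass to $E$. Let $\mu$ be one of its ergodic components with $\mu(E)>0$, and define $c$ by \eqref{eq:c}. If $c(\xi)>0$, then the open set in \eqref{eq:c} meets the orbit of $\mathbf 1_A$. This means that $x+\xi P\subset A$ for some $x$.

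By Lemma \ref{lem:positive} and \eqref{eq:continuity}, there is $q\geq1$ such that
$$c^\flat(q\xi)\geq c^\flat(0)/2>0\qquad\text{for all }\xi\in\OO.$$
Now apply Theorem \ref{thm:formula} to $qP$, which also lies on a circle. The corresponding sequences are $c(q\xi)$ and, by \eqref{eq:continuity}, $c^\flat(q\xi)$. Hence, along a density one set of $n\in S$,
$$\frac1{N_n}\sum_{\xi\in\mathcal E_n}c(q\xi)\geq\frac{c^\flat(0)}2-o(1).$$
For all large $n$ in this set, some $\xi\in\mathcal E_n$ has $c(q\xi)>0$, as required.
\end{proof}

\subsection{Proof of Proposition \ref{prop:sharp}}
\begin{proof}[Proof of Proposition \ref{prop:sharp}]
(1) We adapt the spherical shell construction of \cite{EGMRSS,B86,G94}. Since $P=\{z_1,\dots,z_k\}$ lies on no circle, the vector $(|z_j|^2)_j$ is not in the span of $(1)_j$, $(\operatorname{Re}z_j)_j$ and $(\operatorname{Im}z_j)_j$. So there are integers $\lambda_j$ with
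$$\sum_j\lambda_j=0,\qquad\sum_j\lambda_jz_j=0,\qquad\kappa:=\sum_j\lambda_j|z_j|^2\neq0.$$
If $x_1,\dots,x_k$ is a congruent copy of $q\sqrt nP$, then $\sum_j\lambda_j|x_j|^2=\kappa q^2n$. For a large integer $J$, let
$$A=\Big\{x\in\OO:\big\|\sqrt2\,|x|^2\big\|<\frac1{10J\sum_j|\lambda_j|}\Big\},$$
which has positive density by Weyl's theorem. Put $\beta=\sqrt2\kappa q^2$ and $a(\zeta)=J^{-1}\sum_{l=1}^Je(l\beta|\zeta|^2)$. If $A$ contains a copy of $q\sqrt nP$, then $\|\beta n\|<1/(10J)$, and so $|\langle a\rangle_n|\geq1/2$.

For real $\theta$, every $\omega$ in the orbit closure of $x\mapsto e(\theta|x|^2/2)$ under shifts satisfies $\omega(\zeta)\omega(0)^{-2}\omega(-\zeta)=e(\theta|\zeta|^2)$. Integrating against an invariant probability measure, we deduce that $a\in\mathcal C_3$. If $|\eta|=|\eta'|$, then $a(\eta\zeta)\overline{a(\eta'\zeta)}=|a(\eta\zeta)|^2$, and by Weyl's theorem this has mean $1/J$ on every residue class. Theorem \ref{thm:circles}, with $\Theta=\emptyset$, shows that the $n$ in question have upper density $O(J^{-1/2})$ in $S$. The implied constant is absolute, so it suffices to take $J$ large.

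(2) Let $m\in S$, let $2^l$ be the exact power of $2$ dividing $m$, and put $\beta_m=(1+i)^{-l-1}$. Every $\xi\in\mathcal E_m$ has the form $(1+i)^l(u+iv)$ with $u+v$ odd. Therefore
\begin{equation}\label{eq:half}
\operatorname{Re}(\beta_m\xi)=\frac{u+v}2\equiv\frac12\pmod1\qquad\text{for all }\xi\in\mathcal E_m.
\end{equation}
Let $A$ be the periodic set of $x$ for which the fractional part of $\operatorname{Re}(\beta_{q^2}x)$ lies in $[0,1/2)$. For odd $n\in S$ we have $\beta_{q^2n}=\beta_{q^2}$. So, if $|\xi|^2=q^2n$, exactly one of $x$ and $x+\xi$ lies in $A$. This gives both the density and the missing distances.

(3) For $m\in S$, let
$$U_m=\{\beta\in\C:\|\operatorname{Re}(\beta\xi)\|>1/3\text{ for all }\xi\in\mathcal E_m\}.$$
This set is open and $\OO$-periodic, and it is non-empty by \eqref{eq:half}. If $p=\pi\bar\pi>m$ is split, then $\beta\in U_{mp}$ if and only if both $\pi\beta$ and $\bar\pi\beta$ lie in $U_m$.

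By Hecke's theorem on the equidistribution of the arguments of Gaussian primes, there is a sequence of split primes $p=\pi\bar\pi\to\infty$ along which $\pi/\bar\pi$ tends to a limit outside $\Q(i)$. Along it, $|\lambda\pi+\lambda'\bar\pi|\to\infty$ for each $(\lambda,\lambda')\in\OO^2\setminus\{0\}$. So, by Weyl's criterion, if $\beta$ is uniform in a fixed disc, the pair $(\pi\beta,\bar\pi\beta)$ becomes equidistributed in $(\C/\OO)^2$. Hence the union of the $U_{mp}$ over split $p>m$ is open and dense in $\C$. By Baire's theorem, some $\beta$ belongs to this union for every $m\in S$.

The Bohr set $A=\{x\in\OO:\|\operatorname{Re}(\beta x)\|<1/6\}$ has positive density. For every $m\in S$, it misses the distance $\sqrt{mp}$ for some split $p>m$. It remains to take $m=q^2m'$, where $m'$ is a product of an increasing number of distinct split primes.
\end{proof}

\appendix
\section{Proof of Lemma \ref{lem:null}}\label{appendix}
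We first show that, in any system, for distinct non-zero $w_1,\dots,w_l\in\OO$ and real functions $|f_j|\leq1$,
\begin{equation}\label{eq:vdc}
\limsup_{R\to\infty}\Big\|\E_{\xi\in B_R}\prod_{j=1}^lf_j\circ T^{w_j\xi}\Big\|_{L^2}\ll_{w_1,\dots,w_l}\hk{f_1}_{l+1}.
\end{equation}
By van der Corput's inequality and the invariance of $\mu$, the square of the left hand side is
$$\ll\limsup_{R'\to\infty}\E_{h\in B_{R'}}\limsup_{R\to\infty}\Big|\int\partial_{w_lh}f_l\cdot\E_{\xi\in B_R}\prod_{j<l}(\partial_{w_jh}f_j)\circ T^{(w_j-w_l)\xi}\,d\mu\Big|.$$
The inner upper limit is $O(\hk{\partial_{w_1h}f_1}_l)$. For $l=1$ this follows from $|\int f\,d\mu|\leq\hk f_1$, and for $l>1$ it follows by induction. Next, $h\mapsto w_1h$ maps $B_{R'}$ injectively into $B_{2|w_1|R'}$. So H\"older's inequality gives
$$\limsup_{R'\to\infty}\E_{h\in B_{R'}}\hk{\partial_{w_1h}f_1}_l\ll_{w_1}\Big(\E_h\hk{\partial_hf_1}_l^{2^l}\Big)^{1/2^l}=\hk{f_1}_{l+1}^2,$$
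and this proves \eqref{eq:vdc}.

\begin{proof}[Proof of Lemma \ref{lem:null}]
We may assume that $\hk{f_1}_{k+1}=0$. In the product system $T\times T$, the definition of the seminorms gives
\begin{align*}
\hk{f_1\otimes f_1}_k^{2^k}&=\E_{h_1}\cdots\E_{h_k}\Big(\int\partial_{h_k}\cdots\partial_{h_1}f_1\,d\mu\Big)^2\\
&\leq\E_{h_1}\cdots\E_{h_k}\hk{\partial_{h_k}\cdots\partial_{h_1}f_1}_1^2=\hk{f_1}_{k+1}^{2^{k+1}}=0.
\end{align*}
The square of the sequence in the lemma equals
$$\int(f_k\otimes f_k)\prod_{j<k}(f_j\otimes f_j)\circ(T\times T)^{(z_j-z_k)\xi}\,d(\mu\times\mu).$$
By \eqref{eq:vdc}, with $l=k-1$ and $w_j=z_j-z_k$, its mean over $\xi$ is zero.
\end{proof}

\end{document}
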